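\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.72,hscale=0.76]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{construction}[equation]{Construction}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\rH}{\mathrm H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
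\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\et}{_{\text{\rm \'et}}}
\newcommand{\nr}{_{\mathrm{nr}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Noether--Lefschetz loci as rationality loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which subsets of the base of a smooth projective family can be the exact locus of rational fibres. We first attach to an Azumaya algebra on a smooth projective variety a second variety, which is rational if the Brauer class vanishes and is not stably rational otherwise. We deduce that every Noether--Lefschetz locus is a rationality locus, over a dense open subset of the base and, for a smooth complex base, \'etale locally around every point. This gives a family over a curve whose rational fibres lie exactly over the CM points, and a variety over $\Q$ whose reduction at a large prime is geometrically rational exactly when a given elliptic curve is supersingular. Finally, we decide the rationality of every member of an explicit two-parameter family of tenfolds.
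\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cX\to B$ be a smooth projective family of complex varieties over a connected base. Its \emph{rationality locus} is the set of points $b$ for which $\cX_b$ is rational. For families of curves or surfaces, this set is empty or all of $B$. In general it is a countable union of closed subsets. This was proved by de Fernex and Fusi \cite{dFF} for threefolds, and by Kontsevich and Tschinkel \cite{KT} in all dimensions, following the work of Nicaise and Shinder \cite{NS} on stable rationality.

\medskip

Much less is known about which countable unions occur. Hassett, Pirutka and Tschinkel \cite{HPT} found a family of fourfolds whose rationality locus is dense and is not the whole base, and Schreieder \cite{Sch} gave many more. In these families, the known rational fibres carry an extra Hodge class. Irrationality is proved by the degeneration method of Voisin \cite{Voi} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}, which reaches the very general fibre, and individual fibres with a suitable specialization. The remaining fibres are left undecided. There is a similar gap for cubic fourfolds: a well-known conjecture identifies the rational ones with a union of Noether--Lefschetz divisors \cite{Has,Kuz}, whereas the irrationality theorem of \cite{KKPY} is stated for a very general cubic. As far as we know, the literature contains no smooth projective family whose rationality locus is dense, is not the whole base, and has been determined.

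\medskip

The purpose of this paper is to answer the following two questions affirmatively.
\begin{enumerate}\itemsep=0.2cm
\item Is there a family with a dense and proper rationality locus in which the rationality of \emph{every} fibre can be decided?
\item Can an arbitrary Noether--Lefschetz locus be realized as a rationality locus, locally on the base?
\end{enumerate}
Our method is to encode the locus by the vanishing of a class in $\rH^2\et(-,\mathbb G_m)$, to represent this class by an Azumaya algebra, and to turn the algebra into a variety.

\subsection{A rationality criterion}

Let $S$ be a smooth projective variety of dimension $d$ over an algebraically closed field $k$, with function field $K$. Choose a purely transcendental subfield $F=k(x_1,\dots,x_d)$ over which $K$ is finite and separable. Let $\cA$ be an Azumaya algebra of degree $n$ on $S$, with generic fibre $A$, and assume that $2n$ is invertible in $k$. Consider the $K$-variety
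\[ W_A\colon\quad (t+1)\Nrd_A(z)=t(t-1),\qquad t\neq 0,\pm1 . \]

\begin{thm}[See Theorem \ref{thm:criterion}]\label{thm:intro-criterion}
Let $X$ be a $k$-variety whose function field is that of the Weil restriction $\Res_{K/F}W_A$. If $[\cA]=0$ in $\Br(S)$, then $X$ is rational. Otherwise $\rH^3\nr(k(X)/k,\Z/n)\neq0$, and $X$ is not stably rational.
\end{thm}

No degeneration is used, so there is no genericity assumption on $S$ or $\cA$, and $k$ may be countable.

The ingredients have clear precedents. The unramified class on $W_A$ is obtained by writing one class in two ways with disjoint ramification. This is the mechanism of the Artin--Mumford example \cite{AM}, in the form given to it by Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. For $n=2$, the variety $W_A$ is a quadric fibration over a line, of the kind studied in \cite{CTS93}. The rational fibres of \cite{HPT} can also be explained by a Weil restriction, since a quadric surface is the Weil restriction of a conic. Replacing the conic by $W_A$ is what makes the converse implication provable.

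\subsection{Noether--Lefschetz loci}

From now on, a \emph{family} is a smooth projective morphism with geometrically connected fibres. Given a family $\cS\to B$ over a connected base and an integer $r$, we let
\[ \NL_r(\cS/B)=\{\,b : \rho(\cS_b)\geqslant r\,\} \]
be the set of geometric points of $B$ at which the Picard number is at least $r$. We always assume $1\leqslant r\leqslant b_2$, where $b_2$ is the second Betti number of the fibres.

\begin{thm}[See Theorem \ref{thm:NL}]\label{thm:intro-NL}
Let $B$ be an integral noetherian scheme whose function field has characteristic zero, and let $\cS\to B$ be a family. There are a dense open subset $U\subseteq B$ and a family $\cX\to U$ such that, for every geometric point $b$ of $U$,
\[ \cX_b\text{ is rational}\iff\cX_b\text{ is stably rational}\iff\rho(\cS_b)\geqslant r . \]
If $B$ is a smooth complex variety, such a family also exists over an \'etale neighbourhood of any prescribed point of $B(\CC)$.
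\end{thm}

Applying this to squares of elliptic curves gives the following.

\begin{cor}[See Corollary \ref{cor:applications}]
\hfill
\begin{enumerate}\itemsep=0.2cm
\item There is a family $\cX$ over a dense open subset $U$ of $\Aff^1_\Q\smallsetminus\{0,1\}$ such that, for $\lambda\in U(\CC)$, the fibre $\cX_\lambda$ is rational if and only if the curve $v^2=x(x-1)(x-\lambda)$ has complex multiplication.
\item For every elliptic curve $E$ over $\Q$, there are an integer $N\geqslant1$ and a family $\cX$ over $\Z[1/N]$ such that, for every prime $p\nmid N$, the variety $\cX_{\overline\FF_p}$ is rational if and only if $E$ is supersingular at $p$.
\end{enumerate}
In both cases, the irrational fibres are not stably rational.
\end{cor}

Frei, Hassett and V\'arilly-Alvarado \cite{FHV}, and Maulik and Tayou \cite{MT}, used the vanishing of Brauer classes on reductions of K3 surfaces to produce infinitely many primes of rational reduction. Statement (2) also decides what happens at the other primes.

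\subsection{An explicit family of tenfolds}

The varieties in Theorem \ref{thm:intro-NL} have large dimension. Starting from a single quaternion algebra on a Kummer surface gives a much smaller example. Let $E_\lambda$ be the elliptic curve $v^2=x(x-1)(x-\lambda)$, and let $T_\lambda$ be its point $(0,0)$, of order $2$.

\begin{thm}[See Theorem \ref{thm:tenfolds}]
There is a family of tenfolds $\cX$ over $(\Aff^1_\Q\smallsetminus\{0,1\})^2$ with the following property. A complex fibre $\cX_{\lambda,\mu}$ is rational if some isogeny $E_\lambda\to E_\mu$ induces on $2$-torsion the map with kernel $\langle T_\lambda\rangle$ and image $\langle T_\mu\rangle$. Otherwise, it is not stably rational.
\end{thm}

As a consequence we obtain a family over a curve, defined over $\Q$, with exactly one rational complex fibre (Corollary \ref{cor:one}).

\begin{rem}
We do not claim that every rationality locus is of Noether--Lefschetz type. Our families are built for the purpose, and the method says nothing about cubic fourfolds or about the undecided fibres in \cite{HPT}.
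\end{rem}

\section{Review of unramified cohomology and Azumaya algebras}

\subsection{Unramified cohomology}

\begin{notation}
We let $k$ be an algebraically closed field and $n$ a positive integer invertible in $k$. We fix an isomorphism $\Z/n\simeq\mu_n(k)$. For a field $L\supseteq k$ we write $\rH^i(L)=\rH^i\et(L,\Z/n)$, so that
\[ \rH^1(L)=L^\times/L^{\times n},\qquad \rH^2(L)=\Br(L)[n]. \]
The class of $u\in L^\times$ in $\rH^1(L)$ is denoted $(u)$. Varieties are integral.
\end{notation}

Let $L$ be finitely generated over $k$. Every discrete valuation $\nu$ of $L$ that is trivial on $k$ has a residue map $\partial_\nu\colon\rH^i(L)\to\rH^{i-1}(\kappa(\nu))$. The intersection of the kernels of these maps is the \emph{unramified cohomology} $\rH^i\nr(L/k)=\rH^i\nr(L/k,\Z/n)$. We use the following standard facts, for which we refer to \cite[\S1]{CTO}, \cite{CT95}, \cite[\S1]{Rost} and \cite[Ch.~3]{CTS}.

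\begin{prop}\label{prop:standard}
\hfill
\begin{enumerate}\itemsep=0.2cm
\item Restriction along an extension of finitely generated fields over $k$ preserves unramified classes. So does corestriction along a finite separable extension.
\item Suppose $\partial_\nu(a)=0$, and let $\bar a$ be the specialization of $a$ to $\kappa(\nu)$. Then $\partial_\nu(a\cup(u))=\pm\nu(u)\,\bar a$, with a sign depending only on the degree of $a$.
\item If $L$ is stably rational over $k$, then $\rH^i\nr(L/k)=0$ for $i>0$.
\item If $S$ is a smooth projective $k$-variety, then $\Br(S)\to\Br(k(S))$ is injective and maps $\Br(S)[n]$ into $\rH^2\nr(k(S)/k)$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:specialization}
Let $Y$ be a smooth variety over a field containing $k$, and let $\xi\in\rH^i\et(Y,\Z/n)$. If $\xi$ vanishes at the generic point of $Y$, then it vanishes at every field-valued point of $Y$.
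\end{lem}

\begin{proof}
It suffices to treat the residue field of a point $y\in Y$. A regular system of parameters at $y$ gives a chain of specializations from the generic point to $y$, each realized by a discrete valuation ring mapping to $Y$. So we may replace $Y$ by the spectrum of a complete discrete valuation ring $O$, with residue field $\kappa$ and fraction field $L$. In that case $\rH^i\et(O,\Z/n)\simeq\rH^i(\kappa)$, and this group injects into $\rH^i(L)$.
\end{proof}

\begin{defin}
A $k$-variety $X$ is \emph{obstructed} if $\rH^3\nr(k(X)/k,\Z/n)\neq0$ for some $n$ invertible in $k$.
\end{defin}

\begin{lem}\label{lem:product}
An obstructed variety $X$ is not stably rational, and $X\times Y$ is obstructed for every $k$-variety $Y$.
\end{lem}

\begin{proof}
The first claim is Proposition \ref{prop:standard}-(3). For the second, we may assume $Y$ smooth. Since $Y$ has a $k$-point, Lemma \ref{lem:specialization} applied to $Y_{k(X)}$ shows that $\rH^3(k(X))\to\rH^3(k(X\times Y))$ is injective. This map preserves unramified classes.
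\end{proof}

\subsection{Azumaya algebras and reduced norms}

\begin{thm}[Gabber, Amitsur]\label{thm:GA}
\hfill
\begin{enumerate}\itemsep=0.2cm
\item On a noetherian scheme with an ample line bundle, every torsion class in $\rH^2\et(-,\mathbb G_m)$ is the class of an Azumaya algebra \cite[Theorem 4.2.1]{CTS}.
\item Let $Y$ be the Severi--Brauer variety of a central simple algebra $A$ over a field $L$. The kernel of $\Br(L)\to\Br(L(Y))$ is generated by $[A]$ \cite{Ami}.
\end{enumerate}
\end{thm}

We also need the analogue of (2) in degree three.

\begin{thm}[Rost]\label{thm:Rost}
Let $A$ be a central simple algebra of degree $n$ over a field $L\supseteq k$, let $c\in L^\times$, and let $Y$ be the $L$-variety $\Nrd_A(z)=c$. The kernel of $\rH^3(L)\to\rH^3(L(Y))$ is the cyclic group generated by $[A]\cup(c)$.
\end{thm}

\begin{proof}
We may assume $n\geqslant2$. The variety $Y$ is a torsor under the simply connected absolutely simple group $\mathrm{SL}_1(A)$. By \cite[Part II, Theorem 9.10]{GMS}, the kernel of
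\[ \rH^3(L,\Q/\Z(2))\longrightarrow\rH^3(L(Y),\Q/\Z(2)) \]
is generated by the Rost invariant of $Y$. By \cite{GQ}, this invariant is $\pm[A]\cup(c)$. Finally, $\rH^3(-,\mu_n^{\otimes2})$ injects into $\rH^3(-,\Q/\Z(2))$ for every field containing $k$, by the Merkurjev--Suslin theorem \cite{MS}.
\end{proof}

For $n=2$, this is a case of Arason's theorem on function fields of quadrics \cite{Ara}.

\subsection{Weil restriction}

Let $T'\to T$ be a finite \'etale surjection of noetherian schemes and let $Y$ be a quasi-projective $T'$-scheme. The Weil restriction $\Res_{T'/T}Y$ represents the functor $V\mapsto Y(V\times_TT')$ on $T$-schemes \cite[\S7.6]{BLR}. It commutes with base change on $T$. When $T'$ is a disjoint union of copies of $T$, it is the fibre product of the corresponding pieces of $Y$.

By \'etale descent, Weil restriction therefore preserves open immersions, smoothness, projectivity and geometric integrality of the fibres. For a finite separable field extension $K/F$ we have $\Res_{K/F}\Aff^j_K\simeq\Aff_F^{j[K:F]}$. Hence $\Res_{K/F}$ takes $K$-rational varieties to $F$-rational varieties.

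\section{A rationality criterion}

In this section we prove Theorem \ref{thm:intro-criterion}. The argument is birational, so we phrase it in terms of fields. We assume that $2n$ is invertible in $k$.

\subsection{General setup}

\begin{construction}\label{construction}
Let $F=k(x_1,\dots,x_d)$ be a purely transcendental extension of $k$, and let $K/F$ be a separable field extension of finite degree $m$. Let $A$ be a central simple $K$-algebra of degree $n$ whose class $\alpha$ lies in $\rH^2\nr(K/k)$. Set
\[ \Gamma=\Aff^1\smallsetminus\{0,1,-1\},\qquad P(t)=t\cdot\frac{t-1}{t+1}. \]
Viewing $A$ as an affine space over $K$, define
\[ W=W_A=\{(t,z)\in\Gamma_K\times A:\Nrd_A(z)=P(t)\},\qquad R=\Res_{K/F}W . \]
Since $P$ is a unit on $\Gamma$, the map $W\to\Gamma_K$ is a torsor under $\mathrm{SL}_1(A)$. Thus $W$ and $R$ are smooth, affine and geometrically integral over $K$ and $F$ respectively. The field $F(R)$ has transcendence degree $d+mn^2$ over $k$.
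\end{construction}

\begin{thm}\label{thm:criterion}
The following are equivalent:
\begin{enumerate}\itemsep=0.2cm
\item $\alpha=0$;
\item $F(R)$ is rational over $k$;
\item $F(R)$ is stably rational over $k$;
\item $\rH^3\nr(F(R)/k)=0$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:intro-criterion} follows from this and Proposition \ref{prop:standard}-(4). The main implication is $(4)\Rightarrow(1)$. We construct a class on $W$ and then transfer it to $R$.

\subsection{An unramified class on the norm hypersurface}

The function $t$ is a unit on $W$, so we may define
\[ \omega=\alpha\cup(t)\in\rH^3\et(W,\Z/n). \]

\begin{lem}\label{lem:omega}
\hfill
\begin{enumerate}\itemsep=0.2cm
\item There is a point $w_0\in W(K)$ at which $\omega$ vanishes.
\item The image of $\omega$ in $\rH^3(K(W))$ is unramified over $k$.
\item If $\alpha\neq0$, this image is nonzero.
\end{enumerate}
\end{lem}

\begin{proof}
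For (1), choose $t_0\in\Gamma(k)$ and $z_0\in k^\times$ with $z_0^n=P(t_0)$, and view $z_0$ as a scalar in $A$. Then $w_0=(t_0,z_0)$ lies in $W(K)$. The class $(t_0)$ vanishes because $k$ is algebraically closed.

\medskip

The field $K(W)$ is the function field of the $K(t)$-variety $\Nrd_A(z)=P(t)$. By Theorem \ref{thm:Rost},
\begin{equation}\label{eq:kernel}
\ker\big(\rH^3(K(t))\to\rH^3(K(W))\big)=\langle\,\alpha\cup(P)\,\rangle .
\end{equation}
In particular, in $\rH^3(K(W))$ we have the two expressions
\begin{equation}\label{eq:two}
\omega=\alpha\cup(t)=-\,\alpha\cup\Big(\frac{t-1}{t+1}\Big).
\end{equation}
To prove (2), let $\nu$ be a discrete valuation of $K(W)$ that is trivial on $k$, but not necessarily on $K$. By Proposition \ref{prop:standard}-(1), we have $\partial_\nu(\alpha)=0$. If $\nu(t)=0$, the first expression in \eqref{eq:two} gives $\partial_\nu(\omega)=0$. If $\nu(t)\neq0$, then
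\[ \nu(t-1)=\nu(t+1)=\min(\nu(t),0), \]
and the second expression gives $\partial_\nu(\omega)=0$.

\medskip

For (3), suppose that $\omega$ vanishes in $\rH^3(K(W))$. By \eqref{eq:kernel}, there is an integer $j$ with
\[ \alpha\cup(t)=j\,\alpha\cup(P)\quad\text{in }\rH^3(K(t)). \]
Since $1\neq-1$ in $k$, the function $P$ has simple zeros at $t=0$ and $t=1$. Taking residues at $t=1$ gives $j\alpha=0$ in $\rH^2(K)$. Taking residues at $t=0$ gives $\alpha=j\alpha$. Hence $\alpha=0$.
\end{proof}

\subsection{Transfer to the Weil restriction}

Let $q\colon R_K\to R$ be the projection, which is finite \'etale, and let $e\colon R_K\to W$ be the counit of the Weil restriction. Using the trace map of $q$, we set
\[ \xi=q_*e^*\omega\in\rH^3\et(R,\Z/n). \]

\begin{prop}\label{prop:xi}
The image of $\xi$ in $\rH^3(F(R))$ is unramified over $k$. It is nonzero if $\alpha\neq0$.
\end{prop}

\begin{proof}
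Over a separable closure of $K$, the map $e$ is the projection from a product onto one of its factors. It is therefore dominant, and makes $K(R_K)$ an extension of $K(W)$. The generic value of $\xi$ is obtained by restricting $\omega$ to $K(R_K)$ and then corestricting to $F(R)$. It is unramified by Lemma \ref{lem:omega}-(2) and Proposition \ref{prop:standard}-(1).

\medskip

Assume $\alpha\neq0$. By Lemma \ref{lem:specialization}, it is enough to find one field-valued point of $R$ at which $\xi$ is nonzero. Put $L=K(W)$. As $K/F$ is separable, the multiplication map $K\otimes_FL\to L$ splits off a factor:
\[ K\otimes_FL\simeq L\times L', \]
where $L'$ is a finite \'etale $L$-algebra. We regard both factors as $K$-algebras through the left-hand copy of $K$. On $L$, this is the given $K$-algebra structure. We obtain
\[ R(L)=W(K\otimes_FL)=W(L)\times W(L'). \]
Let $y\in R(L)$ be the point whose first component is the generic point of $W$ and whose second component is the base change of $w_0$. The trace commutes with base change, so
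\[ y^*\xi=\omega_L+\mathrm{tr}_{L'/L}\big((w_0^*\omega)_{L'}\big)=\omega_L \]
by Lemma \ref{lem:omega}-(1). This is nonzero by Lemma \ref{lem:omega}-(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If $\alpha=0$, then $A\simeq\mathrm M_n(K)$, and
\[ (t,g)\longmapsto\big(t,\ \mathrm{diag}(P(t),1,\dots,1)\,g\big) \]
is an isomorphism $\Gamma_K\times\mathrm{SL}_n\to W$. So $W$ is $K$-rational and $R$ is $F$-rational. Since $F$ is rational over $k$, this proves $(1)\Rightarrow(2)$. The implication $(2)\Rightarrow(3)$ is trivial, $(3)\Rightarrow(4)$ is Proposition \ref{prop:standard}-(3), and $(4)\Rightarrow(1)$ is Proposition \ref{prop:xi}.
\end{proof}

\begin{rem}
The $F$-variety $R$ is always geometrically rational. In characteristic zero, the smooth projective models of $F(R)$ over $k$ are therefore rationally connected, by \cite{GHS}.
\end{rem}

\section{The realization problem for Noether--Lefschetz loci}

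We now let the data vary. The following definition records slightly more than the failure of stable rationality, so that it behaves well under products.

\begin{defin}
Let $\Sigma$ be a set of geometric points of a scheme $U$. A family $\cX\to U$ \emph{realizes} $\Sigma$ if $\cX_b$ is rational for every $b\in\Sigma$, and obstructed for every other geometric point $b$.
\end{defin}

\begin{thm}\label{thm:NL}
Let $\cS\to B$ be a family and let $1\leqslant r\leqslant b_2$.
\begin{enumerate}\itemsep=0.2cm
\item Suppose that $B$ is integral and noetherian, with function field of characteristic zero. Then there are a dense open subset $U\subseteq B$ and a family over $U$ realizing $\NL_r(\cS_U/U)$.
\item Suppose that $B$ is a smooth complex variety, and let $b_0\in B(\CC)$. Then there are an \'etale neighbourhood $U$ of $b_0$ and a family over $U$ realizing $\NL_r(\cS_U/U)$.
\end{enumerate}
\end{thm}

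We first express the Noether--Lefschetz locus as the vanishing locus of a single Brauer class. We then construct smooth projective models for Construction \ref{construction} in families.

\subsection{Vanishing loci of Brauer classes}

Let $B$ be a connected affine noetherian scheme. A \emph{Brauer datum} over $B$ is a pair $(\cS,\beta)$, where $\cS\to B$ is a family and $\beta\in\rH^2\et(\cS,\mathbb G_m)$ is a torsion class. By Theorem \ref{thm:GA}-(1), $\beta$ is represented by an Azumaya algebra. We let $V(\beta)$ be the set of geometric points $b$ of $B$ such that $\beta_b=0$ in $\Br(\cS_b)$.

\begin{lem}\label{lem:logic}
Let $(\cS_1,\beta_1)$ and $(\cS_2,\beta_2)$ be Brauer data with $2\beta_1=0$ and $2\beta_2=0$. There are Brauer data $(\cT,\gamma)$ and $(\cT',\gamma')$, with classes killed by $2$, such that
\[ V(\gamma)=V(\beta_1)\cap V(\beta_2),\qquad V(\gamma')=V(\beta_1)\cup V(\beta_2). \]
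\end{lem}

\begin{proof}
Set $\cT=\cS_1\times_B\cS_2$ and $\gamma=\mathrm{pr}_1^*\beta_1+\mathrm{pr}_2^*\beta_2$. Let $b$ be a geometric point. The Brauer group of an algebraically closed field vanishes, so the restrictions of $\gamma_b$ to $\cS_{1,b}\times\{\mathrm{pt}\}$ and $\{\mathrm{pt}\}\times\cS_{2,b}$ are $\beta_{1,b}$ and $\beta_{2,b}$. This proves the first equality. The same argument shows that each $\mathrm{pr}_i^*$ is injective on the Brauer groups of the fibres.

\medskip

Let $\cT'\to\cT$ be the Severi--Brauer scheme of an Azumaya algebra representing $\gamma$, and let $\gamma'$ be the pullback of $\beta_1$ to $\cT'$. By Theorem \ref{thm:GA}-(2) and Proposition \ref{prop:standard}-(4), the kernel of $\Br(\cT_b)\to\Br(\cT'_b)$ is $\{0,\gamma_b\}$. So $\gamma'_b=0$ if and only if $\mathrm{pr}_1^*\beta_{1,b}$ equals $0$ or $\gamma_b$. The first case means $\beta_{1,b}=0$, and the second means $\beta_{2,b}=0$.
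\end{proof}

\begin{prop}\label{prop:encode}
Let $\pi\colon\cS\to B$ be a family over a connected noetherian scheme on which $2$ is invertible, let $1\leqslant r\leqslant b_2$, and let $b_0$ be a geometric point of $B$. There are a connected affine \'etale neighbourhood $B'$ of $b_0$ and a Brauer datum $(\cT,\gamma)$ over $B'$ such that
\[ V(\gamma)=\NL_r(\cS_{B'}/B'). \]
\end{prop}

\begin{proof}
By smooth and proper base change, $\mathrm R^2\pi_*\mu_2$ is locally constant, and its stalk at $b_0$ is the finite $\FF_2$-vector space $H=\rH^2\et(\cS_{b_0},\mu_2)$. Lifting a basis of the stalk, we find a connected affine \'etale neighbourhood $B'$ and a linear map $H\to\rH^2\et(\cS_{B'},\mu_2)$ inducing the identity at $b_0$. As $B'$ is connected, this map induces an isomorphism $H\simeq\rH^2\et(\cS_b,\mu_2)$ at every geometric point $b$ of $B'$. For $h\in H$, let $\beta_h$ be the image of $h$ in $\rH^2\et(\cS_{B'},\mathbb G_m)$.

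\medskip

The Kummer sequence and the divisibility of $\Pic^0(\cS_b)$ give
\[ H(b):=\{h\in H:(\beta_h)_b=0\}\simeq\NS(\cS_b)/2 . \]
Hence $\dim H(b)=\rho(\cS_b)+\tau$, where $\tau=\dim\NS(\cS_b)_{\mathrm{tors}}/2$. The cokernel of the injection
\[ \NS(\cS_b)\otimes\Z_2\longrightarrow\rH^2\et(\cS_b,\Z_2(1)) \]
is the Tate module of the Brauer group, which is torsion free. So $\tau$ can be computed from the torsion of $\rH^2\et(\cS_b,\Z_2(1))$, and does not depend on $b$. We also see that $\dim H\geqslant b_2+\tau\geqslant r+\tau$.

\medskip

It follows that $\rho(\cS_b)\geqslant r$ if and only if $H(b)$ contains a subspace of dimension $r+\tau$. In other words,
\[ \NL_r(\cS_{B'}/B')=\bigcup_{\substack{H'\subseteq H\\ \dim H'=r+\tau}}\ \bigcap_{h\in H'}V(\beta_h). \]
All the index sets are finite and nonempty, so we conclude by repeated use of Lemma \ref{lem:logic}.
\end{proof}

\subsection{Models over a dense open subset}

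\begin{prop}\label{prop:generic}
Let $B$ be an integral affine noetherian scheme whose function field has characteristic zero, and let $(\cS,\beta)$ be a Brauer datum over $B$. After replacing $B$ by a dense open subset, there is a family realizing $V(\beta)$.
\end{prop}

\begin{proof}
Represent $\beta$ by an Azumaya algebra $\cA$ of degree $n$, and shrink $B$ so that $2n$ is invertible. Let $\eta$ be the generic point of $B$, and let $d=\dim\cS_\eta$. Choose a transcendence basis of the function field of $\cS_\eta$ over $\kappa(\eta)$. After shrinking $B$, it defines a finite \'etale surjection $\cS^\circ\to\Omega$, where $\cS^\circ\subseteq\cS$ and $\Omega\subseteq\Aff^d_B$ are open subsets meeting every fibre. Set
\[ \cW=\{(t,z)\in\Gamma\times\cA|_{\cS^\circ}:\Nrd(z)=P(t)\},\qquad\cR=\Res_{\cS^\circ/\Omega}\cW . \]
Then $\cR\to B$ is smooth and quasi-projective, with geometrically integral fibres.

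\medskip

Let $b\colon\Spec(k)\to B$ be a geometric point. Weil restriction commutes with base change. So the function field of $\cR_b$ is the field $F(R)$ of Construction \ref{construction}, for $F=k(\Omega_b)$, $K=k(\cS_b)$ and $A$ the generic fibre of $\cA_b$. By Proposition \ref{prop:standard}-(4), the class of $A$ is unramified, and it vanishes if and only if $\beta_b=0$. By Theorem \ref{thm:criterion}, the variety $\cR_b$ is rational if $b\in V(\beta)$ and obstructed otherwise.

\medskip

By Hironaka's theorem, $\cR_\eta$ is a dense open subset of a smooth projective variety over $\kappa(\eta)$. After shrinking $B$ once more, this inclusion spreads out to an open immersion $\cR\subseteq\cX$, where $\cX\to B$ is a family. Each $\cR_b$ is nonempty, hence dense in $\cX_b$. So $\cX$ realizes $V(\beta)$.
\end{proof}

\subsection{Models near a given point}

The shrinking in Proposition \ref{prop:generic} may remove points of interest. To avoid this we need a simultaneous resolution, which is available for quotients by finite groups.

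We use functorial resolution of singularities in characteristic zero \cite[Theorem 3.36]{Kol}. It is projective, is an isomorphism over the smooth locus, and commutes with smooth morphisms and with extension of the ground field. Actions of algebraic groups lift to it \cite[Proposition 3.9.1]{Kol}.

\begin{lem}\label{lem:quotient}
Let $U$ be a smooth variety over a field of characteristic zero, let $\cY\to U$ be smooth and projective, and let a finite group $G$ act on $\cY$ over $U$. The functorial resolution $\cX$ of $\cY/G$ is smooth and projective over $U$, and every geometric fibre $\cX_b$ is a resolution of $\cY_b/G$.
\end{lem}

\begin{proof}
We may assume that the ground field is algebraically closed. Let $y\in\cY$ be a closed point, with stabilizer $G_y$ and relative tangent space $T$. Lifting $T^\vee$ equivariantly to functions near $y$ gives a $G_y$-equivariant $U$-morphism from a neighbourhood of $y$ to $T\times U$, which is \'etale at $y$.

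Taking invariants in the completed local rings, we see that the induced map from a neighbourhood in $\cY/G_y$ to $(T/G_y)\times U$ is \'etale at the image of $y$. So is $\cY/G_y\to\cY/G$. Thus $\cY/G$ is \'etale locally isomorphic over $U$ to $(T/G_y)\times U$.

By functoriality, $\cX$ is \'etale locally the product of $U$ with the resolution of $T/G_y$. Quotients by $G$ commute with base change in characteristic zero, and the claims follow.
\end{proof}

\begin{construction}\label{construction:compact}
Let $\overline W_n$ be the functorial resolution of the closure of
\[ \{(t,z)\in\Gamma\times\mathrm M_n:\det z=P(t)\} \]
in $\PP^1\times\PP(\mathrm M_n\oplus\Q)$. This is a smooth projective variety over $\Q$, on which $\mathrm{PGL}_n$ acts by conjugation. A power of any ample line bundle on it is linearizable.

An Azumaya algebra $\cA$ of degree $n$ on a $\Q$-scheme $\cS$ defines a $\mathrm{PGL}_n$-torsor. Twisting $\overline W_n$ by this torsor gives a family $\overline\cW_\cA\to\cS$. It contains the hypersurface $\Nrd(z)=P(t)$ as a fibrewise dense open subset.
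\end{construction}

We also need the local structure of a generic projection of a threefold. The following statement combines the stability of generic projections \cite{Mat73} with the normal forms for stable multigerms \cite{Mat69}. In dimension three, these are folds, cusps and swallowtails in general position.

\begin{thm}[Mather]\label{thm:Mather}
Let $S\subseteq\PP^N_\CC$ be a smooth threefold, and let $f\colon S\to\PP^3$ be a general linear projection. Around each $y\in\PP^3$ there are analytic coordinates such that each sheet of $f$ has an equation
\begin{equation}\label{eq:sheet}
x^e+u_2x^{e-2}+\dots+u_e=0,\qquad1\leqslant e\leqslant4,
\end{equation}
where the coefficients $u_i$, taken over all sheets, are pairwise distinct coordinate functions.
\end{thm}

\begin{prop}\label{prop:local}
Let $(\cS,\beta)$ be a Brauer datum over a smooth affine complex variety $B$, and let $b_0\in B(\CC)$. After replacing $B$ by a Zariski neighbourhood of $b_0$, there is a family realizing $V(\beta)$.
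\end{prop}

\begin{proof}
We shrink $B$ around $b_0$ whenever necessary. Let $d$ be the relative dimension of $\cS$, and represent $\beta$ by an Azumaya algebra $\cA$ of degree $n$.

We first reduce to $d=3$. If $d<3$, replacing $\cS$ by $\cS\times\PP^{3-d}$ does not change $V(\beta)$. If $d\geqslant4$, choose a relative hyperplane section $\cD\subset\cS$ that is smooth over $b_0$, hence over $B$. For each geometric point $b$, the Lefschetz theorems show that
\[ \rH^2\et(\cS_b,\mu_n)\to\rH^2\et(\cD_b,\mu_n)\qquad\text{and}\qquad\Pic(\cS_b)\to\Pic(\cD_b) \]
are bijective; see \cite[Ch.~IV, \S3]{Har} for the second map. By the Kummer sequence, $\Br(\cS_b)[n]\to\Br(\cD_b)$ is injective. So $V(\beta|_\cD)=V(\beta)$, and we may lower $d$ by one.

\medskip

Assume $d=3$, and embed $\cS$ in $\PP^N\times B$. Projection from a general centre gives a finite flat morphism $f\colon\cS\to\PP^3\times B$ whose fibre over $b_0$ is as in Theorem \ref{thm:Mather}. Let $m$ be its degree. Let $\Omega\subseteq\PP^3\times B$ be the largest open subset over which $f$ is \'etale. It is fibrewise dense, since the characteristic is zero. Over $\Omega$, the orderings of the $m$ points of a fibre form an $\mathfrak S_m$-torsor. Let $\cZ$ be the normalization of $\PP^3\times B$ in this torsor. The group $\mathfrak S_m$ acts on $\cZ$, and the $m$ tautological maps extend to morphisms $p_1,\dots,p_m\colon\cZ\to\cS$ because $f$ is finite.

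\medskip

We claim that $\cZ$ is smooth over $B$ near $b_0$. Work analytically around a point $(y,b_0)$. On each sheet of $f$, a lift of the function $x$ in \eqref{eq:sheet} generates the local ring over that of $\PP^3\times B$, by Nakayama's lemma. After making its trace zero, its characteristic polynomial again has the form \eqref{eq:sheet}. The coefficients of all these polynomials restrict to distinct coordinates over $b_0$, so they are part of a coordinate system relative to $B$.

For each sheet, replace the coordinates $u_2,\dots,u_e$ by an ordered set of roots $x_1,\dots,x_e$ with sum zero. This gives a finite cover which is smooth over $B$. Over $\Omega$, the torsor of orderings is a disjoint union of copies of this cover. By uniqueness of normalization, the same is true of $\cZ$. The claim follows, and since $\cZ$ is projective over $B$ we may assume that $\cZ\to B$ is smooth.

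\medskip

Now set
\[ \cY=p_1^*\overline\cW_\cA\times_\cZ\dots\times_\cZ p_m^*\overline\cW_\cA . \]
This scheme is smooth and projective over $B$, and $\mathfrak S_m$ acts on it over $B$. Over $\Omega$, the quotient $\cY/\mathfrak S_m$ is the Weil restriction of $\overline\cW_\cA$ along $f^{-1}(\Omega)\to\Omega$.

For every geometric point $b$, the preimage of $\Omega_b$ is dense in $\cY_b$. Indeed, $\cY_b$ is smooth over $\cZ_b$, and $\cZ_b$ is finite over $\PP^3$ and of pure dimension $3$. Hence $\cY_b/\mathfrak S_m$ is a variety, and its function field is the field of Construction \ref{construction} attached to $f_b$ and $\cA_b$. By Theorem \ref{thm:criterion}, the family provided by Lemma \ref{lem:quotient} realizes $V(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NL}]
Statement (2) follows from Propositions \ref{prop:encode} and \ref{prop:local}.

For (1), we may assume that $2$ is invertible on $B$. Apply Proposition \ref{prop:encode} at a geometric generic point, shrink $B'$ so that it is integral, and apply Proposition \ref{prop:generic}. We obtain an integral \'etale $B$-scheme $U'$ and a family $\cX'\to U'$ realizing $\NL_r(\cS_{U'}/U')$. Restricting over a dense open subset $U\subseteq B$, we may assume that $U'\to U$ is finite and surjective. Set $\cX=\Res_{U'/U}\cX'$. For a geometric point $b$ of $U$ we have
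\[ \cX_b=\prod_{b'}\cX'_{b'}, \]
where $b'$ runs over the lifts of $b$ to $U'$. For each of them, $\cS_{b'}=\cS_b$. If $\rho(\cS_b)\geqslant r$, all the factors are rational, and so is $\cX_b$. Otherwise they are all obstructed, and so is $\cX_b$ by Lemma \ref{lem:product}.
\end{proof}

\subsection{CM points, isogeny classes and supersingular primes}

\begin{cor}\label{cor:applications}
Each of the following sets of geometric points is realized by a family over a dense open subset of the base.
\begin{enumerate}\itemsep=0.2cm
\item The points $\lambda$ of $\Aff^1_\Q\smallsetminus\{0,1\}$ for which $E_\lambda$ has complex multiplication.
\item The points $\lambda$ of $\Aff^1_\CC\smallsetminus\{0,1\}$ for which $E_\lambda$ is isogenous to a given complex elliptic curve $E$.
\item The points of $\Spec(\Z)$ at which a given elliptic curve $E/\Q$ has supersingular reduction.
\end{enumerate}
\end{cor}

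\begin{proof}
For elliptic curves over an algebraically closed field,
\[ \rho(E\times E')=2+\operatorname{rank}\Hom(E,E'). \]
Apply Theorem \ref{thm:NL}-(1) to $E_\lambda\times E_\lambda$ with $r=4$, to $E_\lambda\times E$ with $r=3$, and to the square of a smooth model of $E$ with $r=6$. In the last case we use that an elliptic curve is supersingular exactly when its endomorphism ring has rank $4$.
\end{proof}

\begin{rem}
In (1), the rational fibres are dense for the complex topology. Only finitely many of them lie over points of any given number field, since there are finitely many CM $j$-invariants of bounded degree. In (3), the set of primes of rational reduction is infinite \cite{Elk}, and it has density zero when $E$ has no complex multiplication \cite{Ser}.
\end{rem}

\section{An explicit family of tenfolds}

Put $f_\lambda(x)=x(x-1)(x-\lambda)$. For $\lambda,\mu\in\CC\smallsetminus\{0,1\}$, we apply Construction \ref{construction} with $n=2$ and
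\[ F=\CC(x,y),\qquad K=F(w),\quad w^2=f_\lambda(x)f_\mu(y),\qquad A=(x,y)_K . \]
Here $K$ is the function field of the Kummer surface of $E_\lambda\times E_\mu$, and $A$ is a quaternion algebra. To write down the resulting tenfold, substitute $t=t'+t''w$ and $z_i=z_i'+z_i''w$ in
\[ (t+1)\,(z_0^2-xz_1^2-yz_2^2+xyz_3^2)=t(t-1) \]
and compare the coefficients of $1$ and $w$. This gives two equations in twelve variables, to be taken on the open set where $w^2$ and the norm of $t^3-t$ are nonzero.

\subsection{The Brauer class}

\begin{lem}\label{lem:Kummer}
The class $\alpha$ of $A$ is unramified over $\CC$. It vanishes if and only if some homomorphism $E_\lambda\to E_\mu$ induces on $2$-torsion the map with kernel $\langle T_\lambda\rangle$ and image $\langle T_\mu\rangle$.
\end{lem}

\begin{proof}
Let $\nu$ be a discrete valuation of $K$, trivial on $\CC$. If $\nu(x)$ and $\nu(y)$ are both even, then $\partial_\nu(\alpha)=0$. By symmetry we may assume that $\nu(x)$ is odd. In the completion $K_\nu$, the element $f_\lambda(x)/x$ is then a square, and hence so is $f_\mu(y)/x$. In particular $\nu(f_\mu(y))$ is odd, so $y$ specializes to one of $0,\infty,1,\mu$.

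In the first two cases, $f_\mu(y)/y$ is a square in $K_\nu$, and $(x,y)=(x,x)=(x,-1)=0$. In the last two cases, $y$ is a square in $K_\nu$. So $\alpha$ splits over $K_\nu$, and $\partial_\nu(\alpha)=0$.

\medskip

By purity, $\alpha$ lies in the Brauer group of the Kummer K3 surface. By \cite[Proposition 1.3]{SZ}, pullback identifies this group with $\Br(E_\lambda\times E_\mu)$. On $E_\lambda$, the divisor of $x$ is $2T_\lambda-2O$. So $(x)$ is the element $T_\lambda$ of $\rH^1\et(E_\lambda,\mu_2)=E_\lambda[2]$, and similarly for $(y)$. Thus $\alpha$ is the image of $T_\lambda\otimes T_\mu$ in the K\"unneth decomposition
\[ \rH^2\et(E_\lambda\times E_\mu,\mu_2)=(\Z/2)^2\oplus\big(E_\lambda[2]\otimes E_\mu[2]\big). \]
The Weil pairing identifies the last summand with $\Hom(E_\lambda[2],E_\mu[2])$. It sends $T_\lambda\otimes T_\mu$ to the map with kernel $\langle T_\lambda\rangle$ and image $\langle T_\mu\rangle$. The image of the Picard group is $(\Z/2)^2\oplus\Hom(E_\lambda,E_\mu)/2$, where a homomorphism is sent to its restriction to the $2$-torsion. The Kummer sequence now gives the claim.
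\end{proof}

\subsection{The family}

\begin{thm}\label{thm:tenfolds}
There is a family of tenfolds $\cX$ over $B=(\Aff^1_\Q\smallsetminus\{0,1\})^2$ such that a complex fibre $\cX_{\lambda,\mu}$ is rational if $(\lambda,\mu)$ satisfies the condition of Lemma \ref{lem:Kummer}, and is obstructed otherwise.
\end{thm}

\begin{proof}
Let $C$ and $C'$ be the families of smooth projective genus one curves over $B$ with affine equations
\[ u^2=(a^2-1)(a^2-\lambda),\qquad u'^2=(a'^2-1)(a'^2-\mu). \]
The group $G=\{\pm1\}^4$ acts on $C\times_BC'$ by changing the signs of $a,u,a',u'$. On a complex fibre, the field of invariants is $F$, with $x=a^2$ and $y=a'^2$. The product $w=aua'u'$ satisfies $w^2=f_\lambda(x)f_\mu(y)$. Put
\[ I=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}. \]
Define $\theta\colon G\to\mathrm{PGL}_2(\Q)$ by sending the sign change of $a$ to $J$, that of $a'$ to $I$, and the other two to the identity. The twist of $\mathrm M_2$ by $\theta$ is generated by the anticommuting invariant elements $aI$ and $a'J$. It is therefore the quaternion algebra $(x,y)_F$.

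\medskip

Let $G$ act on $\overline W_2\times\overline W_2$ diagonally through $\theta$, followed by the exchange of the two factors for those elements that change the sign of $w$. Set
\[ \cY=(C\times_BC')\times\overline W_2\times\overline W_2, \]
with the diagonal action of $G$. By Galois descent, the generic fibre of $\cY_{\lambda,\mu}/G$ over the $(x,y)$-plane is $\Res_{K/F}\overline\cW_A$. So the function field of $\cY_{\lambda,\mu}/G$ is $F(R)$, of transcendence degree $10$. Let $\cX\to B$ be the family given by Lemma \ref{lem:quotient}. The theorem follows from Theorem \ref{thm:criterion} and Lemma \ref{lem:Kummer}.
\end{proof}

\begin{cor}\label{cor:one}
There is a family over a dense open subset of $\Aff^1_\Q$ in which one complex fibre is rational and no other complex fibre is stably rational.
\end{cor}

\begin{proof}
If $\cX_{\lambda,\lambda}$ is not obstructed, some endomorphism of $E_\lambda$ acts on $E_\lambda[2]$ with rank one. Hence $E_\lambda$ has complex multiplication. For $\lambda=-1$, the automorphism $i\colon(x,v)\mapsto(-x,\sqrt{-1}\,v)$ fixes $T_{-1}$ and exchanges the other two points of order $2$. So $1+i$ acts on the $2$-torsion with kernel and image $\langle T_{-1}\rangle$, and $\cX_{-1,-1}$ is rational.

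\medskip

Consider the family with fibres
\[ \cX_{\lambda,\lambda}\times\cX_{2\lambda+1,\,2\lambda+1},\qquad\lambda\neq0,\ 1,\ -\tfrac12 . \]
The fibre at $\lambda=-1$ is rational. By Lemma \ref{lem:product}, a fibre is obstructed unless both $E_\lambda$ and $E_{2\lambda+1}$ have complex multiplication.

Andr\'e's theorem \cite{And} says that an irreducible curve in $\Aff^2_\CC$ containing infinitely many pairs of CM $j$-invariants is a horizontal line, a vertical line, or a modular curve $\Phi_N=0$. The curve parametrized by $(j(E_\lambda),j(E_{2\lambda+1}))$ is neither horizontal nor vertical. It is not modular either. Indeed, $\Phi_N$ is monic in its first variable, whereas at $\lambda=1$ the first coordinate has a pole and the second does not.

So only finitely many $\lambda$, all algebraic, give unobstructed fibres. It remains to remove from the base those different from $-1$, together with their Galois conjugates.
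\end{proof}

\end{document}
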